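\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\lge}{|\log\varepsilon|}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\weakstar}{\stackrel{\star}{\rightharpoonup}}
\newcommand{\step}[1]{\vskip2mm\noindent\emph{\textbf{#1}}}

\title[Dipoles in any dimension and at any energy scale]
{Topological singularities in any dimension and at any energy scale:
A $\Gamma$-convergence analysis of dipoles and vortex densities}
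\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $\Gamma$-limit of the Ginzburg-Landau energy in a topology that records the total variation of the vorticity at each length scale $\e^s$, $0<s<1$. De Luca and Ponsiglione obtained this limit in the plane for energies of order $\lge$. We treat every dimension $n\ge2$ and every energy scale $E_\e$ with $\e^2E_\e\to0$, and we characterize all possible limits. As a special case we prove the conjecture of Baldo, Jerrard, Orlandi and Soner that, for $n\ge4$, the energy of a diffuse vorticity is given by its mass norm. The lower bound comes from a non-asymptotic inequality: the mass of the mollified Jacobian, integrated over all scales larger than $K\e$, is at most $1+o(1)$ times the energy as $K\to\infty$. In the plane the error is $O(K^{-2})$, and this rate is optimal.

\vskip2mm\noindent Keywords: Ginzburg-Landau model, Jacobian estimates, $\Gamma$-convergence, mass norm.
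\end{abstract}
\maketitle

\section*{Introduction}

The energy of a vortex is spread evenly over the logarithmic scales between the size of its core and the distance at which it is screened. The limit of the vorticity only detects vortices that are never screened, so it misses part of the energy. The aim of this paper is to account for the missing part. Let $\Om\subset\R^n$, $n\ge2$, be a bounded connected open set with Lipschitz boundary. For $u\in H^1(\Om;\R^2)$ consider the Ginzburg-Landau functional
\begin{equation}\label{GL}
GL_\e(u):=\int_\Om\frac12|\nabla u|^2+\frac1{\e^2}W(|u|)\ud x,
\end{equation}
where $W$ is continuous, $W(1)=0$ and $W(t)\ge c_0(1-t)^2$ for some $c_0>0$.

The $\Gamma$-limit of $GL_\e/\lge$ with respect to the convergence of the Jacobians $Ju_\e$ was found by Jerrard and Soner \cite{JS} and by Alberti, Baldo and Orlandi \cite{ABO}, building on the ball construction of Sandier \cite{S} and Jerrard \cite{J}. For energies $\lge\ll E_\e\ll\e^{-2}$ the vorticity may become diffuse. The $\Gamma$-limit in this range was obtained in \cite{JS2} for $n=2$, and by Baldo, Jerrard, Orlandi and Soner \cite{BJOS} for $n=3$. For $n\ge4$ a diffuse vorticity need not be a simple $2$-form, and the lower bounds of \cite{SS,BJOS} only give its comass. Both the sharp lower bound and the upper bound are posed as open problems in \cite[Remark 8]{BJOS}, with the conjecture that the right quantity is the mass. For instance, $dx_1\wedge dx_2+dx_3\wedge dx_4$ has comass $1$ and mass $2$. We are not aware of a previous solution.

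None of these results sees short dipoles or small vortex loops. De Luca and Ponsiglione \cite{DP} proposed to detect them through the measures $|Ju_\e\ast\rho_{\e^s}|$, where $\rho_r$ is a mollifier at scale $r$. For $n=2$ and energies of order $\lge$, they proved that these measures converge to a non-decreasing family of atomic measures, and they computed the corresponding $\Gamma$-limit.

Here we remove both the restriction on the dimension and the restriction on the energy. Let $E_\e>0$ be any energy scale with $\e^2E_\e\to0$, which is the condition that forces $|u_\e|\to1$, and set $N_\e:=E_\e/\lge$. We show in Theorem \ref{main} that, if $GL_\e(u_\e)\le CE_\e$, then along a subsequence
$$
\frac{j(u_\e)}{\sqrt{E_\e}}\to v,\qquad \frac{Ju_\e}{\pi N_\e}\to J,\qquad \frac{|Ju_\e\ast\rho_{\e^s}|}{\pi N_\e}\to\nu^s,
$$
where $j(u)$ is the current and $|\cdot|$ is the mass norm. We determine exactly which triples $(v,J,\nu)$ occur, and we prove that $GL_\e/E_\e$ $\Gamma$-converges to
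$$
\frac12\int_\Om|v|^2\ud x+\pi\int_0^1\nu^s(\Om)\ud s .
$$
The quantization found in \cite{DP} turns out to be special to the planar logarithmic regime. In every other case there is an explicit threshold $s_*$ such that $\nu^s$ vanishes for $s<s_*$, while for $s>s_*$ the defect $\nu^s-|J|$ is an arbitrary non-decreasing family of positive measures. Minimizing over $\nu$ proves the conjecture of \cite{BJOS}.

The lower bound follows from an inequality that holds for every $u$, $\e>0$ and $K\ge2$, with no bound on the energy (Theorem \ref{multi}):
\begin{equation}\label{intro}
\int_{K\e}^\infty\int_{\Om_r}|Ju\ast\rho_r|\ud x\,\frac{\mathrm dr}r\le\big(1+C\omega_n(K)\big)GL_\e(u),
\qquad
\omega_n(K):=\begin{cases}K^{-2}&n=2,\\ K^{-2/3}&n=3,\\ 1/\log K&n\ge4.\end{cases}
\end{equation}
Here $\Om_r:=\{x:\dist(x,\R^n\setminus\Om)>r\}$. The rate is optimal for $n=2$ (Proposition \ref{sharp}). We do not know the optimal rate for $n\ge3$.

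The proof of \eqref{intro} does not use the ball construction. We charge the vorticity at scale $r$ to the energy carried by gradients of size about $1/r$. The tool is a differential inequality for a truncated version of the minimal connection of Brezis, Coron and Lieb \cite{BCL}. Since this splitting of the energy is pointwise, we may slice along different planes at different points and scales, and along several orthogonal planes at once. This is what produces the mass norm. A link between vortices and the level sets of $|\nabla u|$ already appears in the Lorentz space estimates of Serfaty and Tice \cite{ST}; related lower bounds for subquadratic energies are in \cite{VV,CFP}. For the upper bound we multiply independent random translates of one map with polyhedral singularities, and then insert small dipoles.

\section{Notation and preliminary results}

We identify $\R^2$ with $\mathbb C$ and write $B_r$ for $B_r(0)$. All lower bounds will be proved for
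$$
G_\e(u,A):=\int_Ae_\e(u)\ud x,\qquad e_\e(u):=\frac12|\nabla u|^2+\frac{c_0}{\e^2}(1-|u|)^2 .
$$
The functional $G_\e(\cdot,\Om)$ is continuous in $H^1$ and does not exceed $GL_\e$.

\subsection{Mass and flat convergence}
The \emph{mass} $|\xi|$ of a $2$-covector $\xi$ is the infimum of $\sum_i|a_i||b_i|$ over all decompositions $\xi=\sum_ia_i\wedge b_i$. For $n\le3$ it is the Euclidean norm. Set $m:=\lfloor n/2\rfloor$. In suitable orthonormal coordinates, depending on $\xi$,
\begin{equation}\label{normal}
\xi=\sum_{i=1}^m\xi_i\,dx_{2i-1}\wedge dx_{2i},\qquad\text{and hence}\qquad|\xi|\le\sum_{i=1}^m|\xi_i| .
\end{equation}
Total variations of measure-valued $2$-forms are always taken with respect to the mass. The Hodge star identifies such forms with $(n-2)$-currents of the same mass. An \emph{integral boundary} is a form that corresponds to a rectifiable boundary in $\Om$ with integer multiplicity and finite mass. For $n=2$ this is a finite sum of Dirac masses with integer weights. A form is \emph{exact} if it is the differential of a distribution. By de Rham's theorem, exactness is preserved under distributional limits.

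The \emph{flat norm} of $J$ is the supremum of $\langle J,\f\rangle$ over all $\f$ with compact support in $\Om$ and $\Lip\f\le1$. The symbol $\weakstar$ denotes convergence in duality with $C_c(\Om)$.

\subsection{Jacobian and current}
We set $j(u):=u_1\,du_2-u_2\,du_1$ and $Ju:=du_1\wedge du_2=\frac12dj(u)$. Then $|j(u)|\le|u||\nabla u|$ and $|Ju|\le\frac12|\nabla u|^2$. Since $j(uz)=|z|^2j(u)+|u|^2j(z)$, we have
\begin{equation}\label{product}
\|j(uz)-j(u)-j(z)\|_{L^1}\le C\e\big(GL_\e(u)+GL_\e(z)\big)\qquad\text{if }|u|,|z|\le1 .
\end{equation}
We will use the following result (see also \cite[Theorem 1]{BJOS}).

\begin{theorem}[\cite{JS,ABO}]\label{abo}
If $GL_\e(u_\e)\le C\lge$, then every distributional limit point of $Ju_\e/\pi$ is an integral boundary. Conversely, for every integral boundary $T$ there are maps $u_\e$ with $Ju_\e\to\pi T$ in distributions and $GL_\e(u_\e)/\lge\to\pi|T|(\Om)$.
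\end{theorem}

In the second assertion we may assume $|u_\e|\le1$. Indeed, replacing $u$ by $u/\max\{1,|u|\}$ does not increase the energy and changes $j(u)$ by at most $C\e\,GL_\e(u)$ in $L^1$.

To pass to circle-valued maps we use the averaged projection of \cite{HKL}. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. For smooth $u$ and $y\in B_{1/8}\subset\R^2$, the map $u_y:=u-\chi(|u|)y$ vanishes exactly on $\{u=y\}$. Outside this set we define $j_y:=j(u_y/|u_y|)$, and we write $\Av$ for the average over $y\in B_{1/8}$. Where $|u|\ge\frac12$ we have $j_y=j(u)/|u|^2$. A direct computation gives
\begin{align}
&|j_y|\le\frac{|\nabla u|}{|u|},\qquad|j(u)-j_y|\le3\big|1-|u|\big||\nabla u|&&\text{where }|u|\ge\tfrac12,\label{out}\\
&|j_y|+|j(u)-j_y|\le C\frac{|\nabla u|}{|u-y|}&&\text{where }|u|<\tfrac12.\label{in}
\end{align}
Suppose that $U\subset\R^2$ is bounded and open and that $u$ is smooth near $\overline U$. Almost every $y$ is a regular value of $u$. For such $y$ we have $j_y\in L^1(U)$ and
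\begin{equation}\label{split}
dj_y=2\pi\mu_y,\qquad Ju=\pi\mu_y+\tfrac12d\big(j(u)-j_y\big)\qquad\text{in }U,
\end{equation}
where $\mu_y$ is a finite sum of Dirac masses with weights $\pm1$, located on $\{u=y\}$.

\subsection{Mollifiers}
We fix a radial function $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$, and set $\rho_r:=r^{-n}\rho(\cdot/r)$. Forms on $\Om$ are extended by zero before they are mollified. We have
\begin{equation}\label{moll}
\int_{\Om_r}|d\beta\ast\rho_r|\ud x\le\frac Cr\|\beta\|_{L^1(\Om)},\qquad\|\rho_r-\rho_r\ast\rho_{r'}\|_{L^1}\le C\frac{r'}r .
\end{equation}

\section{Pairing construction}\label{sec:pair}

In this section we prove \eqref{intro}. Unless otherwise stated, constants depend only on $n$, $\rho$ and $c_0$.

Let $U\subset\R^2$ be bounded and open. Let $\mu=\sum_id_i\delta_{x_i}$ be a finite sum, with $d_i=\pm1$ and distinct $x_i\in U$. A \emph{pairing} joins some disjoint pairs of points of opposite sign by segments, and joins some of the other points to a nearest point of $\partial U$. The remaining points are called \emph{free}. We denote by $\ell$ the total length of the segments, by $M$ the number of free points, and by $\mu'$ the restriction of $\mu$ to the free points. If $\psi$ is Lipschitz on $\R^2$ and vanishes outside $U$, then
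\begin{equation}\label{pair}
|\langle\mu-\mu',\psi\rangle|\le\ell\Lip\psi .
\end{equation}
For $\lambda>0$ let $F(\lambda)$ be the minimum of $M+\lambda\ell$ over all pairings. The function $F$ is bounded, non-decreasing, concave and piecewise affine. By \eqref{pair},
\begin{equation}\label{dual}
|\langle\mu,\psi\rangle|\le F(\lambda)\qquad\text{if }|\psi|\le1,\quad\Lip\psi\le\lambda,\quad\psi=0\text{ outside }U .
\end{equation}
Given a parameter $\Lambda\ge1$, we set
$$
w(t):=\frac{\min\{1,(\Lambda/t)^{1/3}\}}{3+\log\Lambda}\,\mathbf 1_{\{t>1\}},\qquad
f_\lambda(p):=\int_0^\infty(p-t)_+\,w(t/\lambda)\ud t .
$$
The function $\overline w(t):=\int_t^\infty w(\tau)\,\mathrm d\tau/\tau$ satisfies
\begin{equation}\label{w}
\overline w(1)=1,\qquad\overline w\ge3w .
\end{equation}

\begin{proposition}\label{planar}
Let $j\in L^1(U)$ be a $1$-form with $dj=2\pi\mu$ in $U$. Then for every $\lambda>0$
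\begin{equation}\label{Fbound}
\pi F(\lambda)\le\int_Uf_\lambda(|j|)\ud x .
\end{equation}
Moreover, for every Lipschitz function $\f\ge0$ with compact support in $U$,
\begin{equation}\label{weighted}
\pi|\langle\mu,\f\rangle|\le\int_{\{\f>0\}}\Big(\f+\frac{\Lip\f}\lambda\Big)f_\lambda(|j|)\ud x .
\end{equation}
\end{proposition}

\begin{proof}
Set $H(t):=\int_U(|j|-t)_+\ud x$. Let $t$ be a point of differentiability of $F$ and take a pairing that is optimal for $F(t)$. Then $\ell=F'(t)$ and $M=F(t)-tF'(t)$. Let $X_+$ and $X_-$ be the sets of positive and negative free points. By optimality, each free point is at distance at least $1/t$ from $\partial U$, and $\dist(X_+,X_-)\ge2/t$. Hence
$$
\psi:=\big(1-t\dist(\cdot,X_+)\big)_+-\big(1-t\dist(\cdot,X_-)\big)_+
$$
is $t$-Lipschitz, vanishes outside $U$ and equals $\pm1$ on $X_\pm$. Also $|\{\psi\ne0\}|\le\pi M/t^2$. We test $dj=2\pi\mu$ with $(|\psi|-\eta)_+\operatorname{sign}\psi$, which has compact support in $U$, and let $\eta\to0$. Together with \eqref{pair}, this gives
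$$
2\pi(M-t\ell)\le2\pi\langle\mu,\psi\rangle\le t\int_{\{\psi\ne0\}}|j|\ud x\le tH(t)+\pi M .
$$
In terms of $F$, we have obtained the differential inequality
$$
\pi\Big(\frac{F(t)}t-3F'(t)\Big)\le H(t) .
$$
Multiply by $w(t/\lambda)$ and integrate by parts. By \eqref{w} and $F'\ge0$,
$$
\int_Uf_\lambda(|j|)\ud x=\int_\lambda^\infty H(t)w(t/\lambda)\ud t
\ge\pi F(\lambda)+\pi\int_\lambda^\infty(\overline w-3w)(t/\lambda)F'(t)\ud t\ge\pi F(\lambda).
$$

To prove \eqref{weighted}, set $h:=\Lip\f/\lambda$ and write $\f=h\sum_{i\ge0}\psi_i$, where $\psi_i:=\min\{1,(\f/h-i)_+\}$. Apply \eqref{dual} and \eqref{Fbound} to $\psi_i$ in the open set $\{\f>ih\}$. Then sum over $i$, using that $h\sum_{i\ge0}\mathbf 1_{\{\f>ih\}}\le(\f+h)\mathbf 1_{\{\f>0\}}$.
\end{proof}

The next lemma shows that, for large $\Lambda$, the contributions of orthogonal planes can be added at a small cost. For $n\le3$ we set $g_\lambda:=f_\lambda$ and $A:=1$. For $n\ge4$ we set
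$$
g_\lambda(p):=f_\lambda(p)+m\int_{\Lambda\lambda}^\infty(p-t)_+\,w(t/\lambda)\ud t,\qquad A:=1+\frac{3m}{3+\log\Lambda}.
$$
For $\delta,\e>0$ we also define
$$
h_\delta(p):=\min\big\{\tfrac12p^2,\ 3(\delta/\e)^{1/3}p^{5/3}\big\}.
$$

\begin{lemma}\label{planes}
We have $g_\lambda(p)=0$ for $p\le\lambda$, and
\begin{gather}
\sum_{i=1}^mf_\lambda(p_i)\le g_\lambda(p)\qquad\text{if }\sum_{i=1}^mp_i^2\le p^2,\label{super}\\
\int_0^{\delta/(\Lambda\e)}g_\lambda(p)\frac{\mathrm d\lambda}\lambda\le A\,h_\delta(p).\label{total}
\end{gather}
\end{lemma}

\begin{proof}
The first assertion is clear, and so is \eqref{super} when $m=1$. Let $m\ge2$. For $0<\theta\le1$ we have $w(\theta t)\le w(t)+\theta^{-1/3}w(t)\mathbf 1_{\{t>\Lambda\}}$. Therefore
$$
f_\lambda(\theta p)=\theta^2\int_0^\infty(p-t)_+w(\theta t/\lambda)\ud t\le\theta^2f_\lambda(p)+\int_{\Lambda\lambda}^\infty(p-t)_+w(t/\lambda)\ud t .
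$$
Summing over $\theta=p_i/p$ gives \eqref{super}. By Fubini's theorem,
$$
\int_0^\infty g_\lambda(p)\frac{\mathrm d\lambda}{\lambda}=\big(\overline w(1)+m\overline w(\Lambda)\big)\frac{p^2}2=A\frac{p^2}2 .
$$
Moreover $g_\lambda(p)\le A(\Lambda\lambda)^{1/3}p^{5/3}$, since $\int_0^p(p-t)t^{-1/3}\ud t\le p^{5/3}$. These two facts give \eqref{total}.
\end{proof}

We now compare $j_y$ with the energy density.

\begin{lemma}\label{pointwise}
For every $a>0$ there is $C_a>0$ such that, for every smooth $u$ and all $\delta,\e>0$,
$$
\Av\Big[h_\delta(|j_y|)+\frac{a\delta}\e|j(u)-j_y|\Big]\le(1+C_a\delta^2)\,e_\e(u)
$$
at every point. Where $|u|\ge\frac12$, the same holds with $\frac12|\nabla u|^2$ in place of $h_\delta(|j_y|)$.
\end{lemma}

\begin{proof}
Set $q:=|\nabla u|$ and $\tau:=|1-|u||$. Suppose first that $|u|\ge\frac12$, and use \eqref{out}. If $q\ge C_1\delta/\e$, with $C_1$ a large absolute constant, then $h_\delta(|j_y|)\le h_\delta(2q)\le\frac12q^2$. Otherwise
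$$
h_\delta(|j_y|)\le\frac{q^2}{2|u|^2}\le\frac{q^2}2+3\tau q^2\le\frac{q^2}2+3C_1\frac{\delta\tau q}\e .
$$
In both versions of the statement, the left-hand side is thus at most
$$
\frac{q^2}2+C_a\frac{\delta\tau q}\e\le\frac{q^2}2+c_0\frac{\tau^2}{\e^2}+C_a\delta^2q^2 .
$$
If $|u|<\frac12$, then $q^2+\e^{-2}\le Ce_\e(u)$. By \eqref{in} and $\Av|u-y|^{-5/3}\le C$, the left-hand side is at most
$$
C_a\big(\delta^{1/3}\e^{-1/3}q^{5/3}+\delta\e^{-1}q\big)\le C_a(\delta^{1/3}+\delta)\,e_\e(u).
$$
By Young's inequality, $C_a(\delta^{1/3}+\delta)\le1+C_a'\delta^2$.
\end{proof}

\begin{theorem}\label{multi}
Let $\Om\subset\R^n$ be any open set, $u\in H^1_{\rm loc}(\Om;\R^2)$, $\e>0$, $K\ge2$ and $K\e<R\le\infty$. Set $Q_R:=\{|u|>\frac12,\ |\nabla u|<\frac1{2R}\}$. Then, with $\omega_n$ as in \eqref{intro},
\begin{equation}\label{multieq}
\int_{K\e}^R\int_{\Om_r}|Ju\ast\rho_r|\ud x\,\frac{\mathrm dr}r+\frac12\int_{Q_R}|\nabla u|^2\ud x\le\big(1+C\omega_n(K)\big)\,G_\e(u,\Om).
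\end{equation}
\end{theorem}

\begin{proof}
By the Meyers-Serrin theorem and Fatou's lemma we may assume that $u$ is smooth in $\Om$. Let $L\ge1$ be a further parameter.

\step{Step 1: A single scale.} We claim that
\begin{equation}\label{single}
\int_{\Om_r}|Ju\ast\rho_r|\ud x\le\Av\int_\Om A'g_{L/r}(|j_y|)+\frac Cr|j(u)-j_y|\ud x ,
\end{equation}
where $A'=1+C/L$ in general, and $A'=1$ if $n=2$ and $L\ge\|\nabla\rho\|_{L^1}$.

In the latter case, let $|\zeta|\le1$ have compact support in $\Om_r$. The function $\psi:=\zeta\ast\rho_r$ is supported in some open set $U\subset\subset\Om$, and satisfies $|\psi|\le1$ and $\Lip\psi\le L/r$. We estimate $\langle Ju,\psi\rangle$ by \eqref{split}, \eqref{dual} and \eqref{Fbound}. Averaging in $y$ and taking the supremum over $\zeta$ gives \eqref{single}.

In the general case, fix $x\in\Om_r$ and choose coordinates in which $\xi:=Ju\ast\rho_r(x)$ has the form \eqref{normal}. Set $\f:=\rho_r(x-\cdot)$, so that $\Lip\f\le Cr^{-n-1}$. The coefficient $\xi_i$ is the integral of $\f$ against the Jacobians of the restrictions of $u$ to the planes parallel to the $(x_{2i-1},x_{2i})$-plane. Let $j_y^{i}$ be the restriction of $j_y$ to these planes. On each plane we apply \eqref{split} and \eqref{weighted} with $\lambda=L/r$, and average in $y$. Integrating over the planes, we get
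$$
|\xi_i|\le\Av\int_{B_r(x)}\Big(\f+\frac C{Lr^n}\Big)f_{L/r}(|j_y^{i}|)+\frac C{r^{n+1}}|j(u)-j_y|\ud z .
$$
Since $\sum_i|j_y^{i}|^2\le|j_y|^2$, inequalities \eqref{normal} and \eqref{super} yield
$$
|Ju\ast\rho_r|(x)\le\Av\int_{B_r(x)}\Big(\rho_r(x-z)+\frac C{Lr^n}\Big)g_{L/r}(|j_y|)+\frac C{r^{n+1}}|j(u)-j_y|\ud z .
$$
The right-hand side does not depend on the coordinates. Integrating in $x$ proves \eqref{single}.

\step{Step 2: Integration over the scales.} Set $\delta:=\Lambda L/K\ge1/K$ and integrate \eqref{single} over $(K\e,R)$ with respect to $\mathrm dr/r$. The parameter $\lambda=L/r$ ranges over $(L/R,\delta/(\Lambda\e))$. On $Q_R$ we have $|j_y|<1/R$ by \eqref{out}, so $g_\lambda(|j_y|)=0$ there. By \eqref{total}, the left-hand side of \eqref{multieq} is at most
$$
AA'\int_\Om\Av\Big[h_\delta(|j_y|)\mathbf 1_{\Om\setminus Q_R}+\frac12|\nabla u|^2\mathbf 1_{Q_R}+\frac{C\delta}\e|j(u)-j_y|\Big]\ud x .
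$$
By Lemma \ref{pointwise} this is at most $AA'(1+C\delta^2)G_\e(u,\Om)$. It remains to choose the parameters. For $n=2$ we take $\Lambda=1$ and $L=1+\|\nabla\rho\|_{L^1}$. For $n=3$ we take $\Lambda=1$ and $L=K^{2/3}$. For $n\ge4$ we take $\Lambda=L=K^{1/4}$.
\end{proof}

\begin{proposition}\label{sharp}
Let $n=2$ and assume that $W(t)\le C(1-t)^2$ near $t=1$. There is $c>0$ such that, for all $K\ge2$ and $\e>0$, there are a disk $\Om$ and a map $u$ with $0<GL_\e(u)<\infty$ for which the left-hand side of \eqref{intro} is at least $(1+cK^{-2})GL_\e(u)$.
\end{proposition}

\begin{proof}
By scaling we may take $\e=1$. Let $b>0$ be small and let $T$ be a large multiple of $2\pi K$. Set $\Om:=B_{4T}$ and $u(x):=a(|x|)x/|x|$, where
$$
a(t)^2:=\min\{t^2,1\}+\frac bt\sin\Big(\frac t{2K}\Big)\mathbf 1_{[2\pi K,T]}(t).
$$
Then $GL_1(u)\le(\pi+Cb^2)\log T+C_K$. The Jacobian equals $(a^2)'(|x|)/(2|x|)$ and has integral $\pi$. Hence $\int_{\Om_r}|Ju\ast\rho_r|\ge\pi$ for all $r\le T$. For $r\in[K,2K]$ and $10K<|x|<T-2K$,
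$$
Ju\ast\rho_r(x)=\frac{b\,c_r}{4K|x|^2}\cos\Big(\frac{|x|}{2K}\Big)+O_K(|x|^{-3}),\qquad c_r:=\int\rho(z)\cos\Big(\frac{rz_1}{2K}\Big)\ud z\ge\cos1 .
$$
Thus the left-hand side of \eqref{intro} is at least $(\pi+c'b/K)\log T-C_K$, with $c'>0$. Choose $b$ to be a small multiple of $1/K$, and then $T$ large.
\end{proof}

We close the section with a Jacobian estimate of a known type (compare \cite{JS,JSp}), which follows quickly from Proposition \ref{planar}.

\begin{lemma}\label{few}
Let $U\subset\R^2$ be bounded and open, let $u$ be smooth near $\overline U$, and let $\sigma,\e\in(0,1)$. There is a finite sum $\mu'$ of Dirac masses with weights $\pm1$ such that
$$
|\mu'|(U)\le\frac{C\,G_\e(u,U)}{(1-\sigma)\lge},\qquad|\langle Ju-\pi\mu',\psi\rangle|\le C\e^\sigma G_\e(u,U)\Lip\psi
$$
for every Lipschitz function $\psi$ with compact support in $U$.
\end{lemma}

\begin{proof}
By Lemma \ref{pointwise} there is a regular value $y$ with
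$$
\int_Uh_1(|j_y|)+\e^{-1}|j(u)-j_y|\ud x\le CG_\e(u,U).
$$
Apply \eqref{Fbound} to $\mu_y$ with $\Lambda=1$, and integrate over $(\e^{-\sigma},\e^{-1})$ with respect to $\mathrm d\lambda/\lambda$. By \eqref{total} and the monotonicity of $F$, we get $(1-\sigma)\lge F(\e^{-\sigma})\le CG_\e(u,U)$. Let $\mu'$ be the free part of a pairing that is optimal for $F(\e^{-\sigma})$. Both estimates now follow from \eqref{pair} and \eqref{split}.
\end{proof}

\section{Construction of vortex configurations}

This section provides the building blocks of the recovery sequences. A \emph{simple cycle} is a finite sum $P$ of oriented $(n-2)$-simplices with $\partial P=0$, any two of which meet in a set of dimension at most $n-3$. For $n=2$ we mean a finite set of points with signs. We regard $P$ as a closed measure-valued $2$-form. For a closed $2$-form $\beta$ with compact support in $\R^n$, the Biot-Savart field $\mathcal B\beta:=d^*(-\Delta)^{-1}\beta$ satisfies $d\mathcal B\beta=\beta$. It is given by convolution with a kernel of size $|x|^{1-n}$.

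The following construction is standard (compare \cite{ABO,BJOS}). We include it because we need precise information on the cores.

\begin{lemma}\label{block}
Let $P$ be a simple cycle and $j_P:=2\pi\mathcal BP$. There are locally Lipschitz maps $U_\e:\R^n\to\R^2$ with $|U_\e|=\min\{1,\dist(\cdot,\supp P)/\e\}$ and $j(U_\e)=|U_\e|^2j_P$ such that, for every bounded open set $V$,
$$
|\{|U_\e|<1\}|\le C_P\e^2,\qquad\|j(U_\e)-j_P\|_{L^1}\le C_P\e,\qquad\limsup_{\e\to0}\int_V\frac{|\nabla U_\e|^2}{2\lge}\ud x\le\pi|P|(\overline V).
$$
\end{lemma}

\begin{proof}
Write $j_P=\sum_Sj_S$, where $j_S$ is the contribution of the simplex $S$. Set $d_S:=\dist(\cdot,S)$. In coordinates in which $S\subset\Pi:=\{x_1=x_2=0\}$,
$$
j_S(x)=\pm c_n\Big(\int_S|x-z|^{-n}\ud\mathcal H^{n-2}(z)\Big)(x_1\,dx_2-x_2\,dx_1).
$$
With $\Pi$ in place of $S$, the same formula gives the angular form around $\Pi$. Hence
$$
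|j_S|\le\min\{1/\dist(\cdot,\Pi),\ C/d_S\}.
$$
The circulation of $j_P$ along a loop that avoids $\supp P$ is $2\pi$ times a linking number. So $j_P=j(U)$ for a smooth map $U:\R^n\setminus\supp P\to\mathcal S^1$. We set $U_\e:=\min\{1,\dist(\cdot,\supp P)/\e\}U$. The first two estimates follow, and the Dirichlet energy of $U_\e$ on $\{|U_\e|<1\}$ is bounded.

The function $d_S^{-2}$ is integrable over the points of $V$ whose projection on $\Pi$ is not in $S$. On the other points we use $|j_S|\le1/\dist(\cdot,\Pi)$. For every $t>0$ this gives
$$
\int_{V\cap\{d_S>\e\}}|j_S|^2\ud x\le2\pi\lge\,\mathcal H^{n-2}\big(S\cap(V+B_t)\big)+C_t .
$$
Finally, $|j_S||j_{S'}|$ is locally integrable for $S\ne S'$. This is clear if $S\cap S'=\emptyset$. Otherwise $d_{S\cap S'}\le C(d_S+d_{S'})$, so $|j_S||j_{S'}|\le C(d_S^{-1}+d_{S'}^{-1})d_{S\cap S'}^{-1}$, and H\"older's inequality applies with exponents $\frac53$ and $\frac52$.
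\end{proof}

\begin{proposition}\label{random}
Let $\beta$ be a smooth $1$-form with compact support in $\R^n$, and let $M_\e\to\infty$ with $\e^2M_\e\to0$. There are maps $u_\e\in H^1(\Om;\R^2)$ with $|u_\e|\le1$ and $|\{|u_\e|<1\}|=o(\e^2M_\e\lge)$, such that $j(u_\e)/M_\e\to\beta$ in $L^1(\Om)$ and
$$
GL_\e(u_\e)\le\frac{M_\e^2}2\int_\Om|\beta|^2\ud x+\frac{M_\e\lge}2\int_\Om|d\beta|\ud x+o\big(M_\e^2+M_\e\lge\big).
$$
\end{proposition}

\begin{proof}
\emph{\textbf{Step 1: Polyhedral approximation.}} There are simple cycles $P_h$, supported in a fixed ball, and integers $q_h\ge1$ such that
\begin{equation}\label{poly}
\frac{2\pi}{q_h}P_h\to d\beta\quad\text{weakly as measures in }\R^n,\qquad\frac{2\pi}{q_h}|P_h|(\R^n)\to\int_{\R^n}|d\beta|\ud x .
\end{equation}
This is elementary for $n=2$. For $n\ge3$ we use \cite[4.2.24]{F}: a compactly supported normal current is a flat limit of real polyhedral chains, supported in a fixed ball, whose masses and boundary masses converge to those of the current. In our case the boundary masses tend to zero, so we may subtract the cones over the boundaries and obtain cycles. On a fixed simplicial complex the cycles with rational coefficients are dense, and we clear denominators. Finally, we replace each simplex $S$ of multiplicity $k$ by $k$ cones over $\partial S$, with generic vertices close to the barycenter of $S$. This gives a simple cycle, with an arbitrarily small change in flat norm and in total mass.

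\step{Step 2: Random translates.} Write $\beta=\mathcal Bd\beta+d\psi$ with $\psi$ smooth. Fix $t>0$, $P=P_h$ and $q=q_h$, and set
$$
\beta':=d\psi+q^{-1}j_P\ast\rho_t,\qquad k:=\lfloor M_\e/q\rfloor .
$$
Let $y_1,\dots,y_k$ be independent random points with density $\rho_t$. With $U_\e$ as in Lemma \ref{block}, define
$$
u:=e^{iM_\e\psi}\prod_{l=1}^kZ_l,\qquad Z_l:=U_\e(\cdot-y_l),\qquad D_l:=dZ_l+i\frac{M_\e}kZ_l\,d\psi .
$$
Then $du=e^{iM_\e\psi}\sum_lD_l\prod_{l'\ne l}Z_{l'}$. By independence and $|Z_l|\le1$, at every point
$$
\mathbb E|\nabla u|^2\le k\,\mathbb E|D_1|^2+k^2\big|\mathbb E[\overline Z_1D_1]\big|^2 .
$$
As $\e\to0$ we have, uniformly on $\Om$,
$$
\mathbb E[\overline Z_1D_1]=\Big(\frac12d|U_\e|^2+i\,j(U_\e)\Big)\ast\rho_t+i\frac{M_\e}k\big(|U_\e|^2\ast\rho_t\big)d\psi\longrightarrow iq\beta' .
$$
Moreover $|\{|u|<1\}|\le C_Pk\e^2$, so the potential energy is $O(M_\e)$. By Lemma \ref{block},
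\begin{equation}\label{mean}
\mathbb E\,GL_\e(u)\le\frac{M_\e^2}2\Big(\int_\Om|\beta'|^2\ud x+o(1)\Big)+M_\e\lge\Big(\frac\pi q|P|(\overline{\Om+B_t})+o(1)\Big).
\end{equation}

Next, $j(u)/M_\e=|u|^2X_\e$, where $X_\e:=d\psi+M_\e^{-1}\sum_lj_P(\cdot-y_l)$. By the law of large numbers in $L^1(\Om)$, we have $\|X_\e-\beta'\|_{L^1}\to0$ in probability. Since $|\{|u|<1\}|\to0$, the same is true for $j(u)/M_\e$. Thus $\|j(u)/M_\e-\beta'\|_{L^1}=o(1)$ on an event of probability $1-o(1)$. The energy is non-negative, so some outcome in this event satisfies $GL_\e(u)\le(1+o(1))\mathbb E\,GL_\e(u)$.

We now let $h\to\infty$ and then $t\to0$. By \eqref{poly}, $\beta'\to\beta$ uniformly on $\Om$, and the upper limit of $\frac\pi q|P|(\overline{\Om+B_t})$ is at most $\frac12\int_\Om|d\beta|$. The conclusion follows from \eqref{mean} by a diagonal argument.
\end{proof}

\begin{remark}[The unit dipole]\label{dipole}
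Let $P_0$ be the boundary of an $(n-1)$-simplex contained in $B_{1/2}$, and let $m_0$ be its mass. Outside $\overline B_{1/2}$ the form $j_{P_0}$ is exact. Hence the phase of the maps of Lemma \ref{block} can be cut off in $B_1\setminus B_{3/4}$. For small $\eta$ we obtain maps $V_\eta$ with $|V_\eta|\le1$ and $V_\eta=1$ outside $B_1$, such that
$$
|\{|V_\eta|<1\}|\le C\eta^2,\qquad\|j(V_\eta)\|_{L^1}\le C,\qquad\frac12\int|\nabla V_\eta|^2\ud x\le(\pi m_0+o(1))|\log\eta| .
$$
By \eqref{moll}, $\|(JV_\eta-\pi P_0)\ast\rho_r\|_{L^1}\le C\eta/r$. Therefore $\|JV_\eta\ast\rho_r\|_{L^1}\to\pi m_0$ whenever $r\to0$ and $\eta/r\to0$.
\end{remark}

\section{$\Gamma$-convergence of $GL_\e$}

From now on $\Om$ is bounded, connected and Lipschitz, and $\e$ runs along a sequence tending to zero. Let $E_\e>0$ satisfy $\e^2E_\e\to0$, and set $N_\e:=E_\e/\lge$. After passing to a subsequence, the limits
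$$
E:=\lim E_\e,\qquad N:=\lim N_\e,\qquad\kappa:=\lim\frac{\sqrt{E_\e}}\lge,\qquad\alpha:=\lim\frac{\log E_\e}\lge
$$
exist, with $E,N,\kappa\in[0,\infty]$ and $\alpha\in[-\infty,2]$. We define the threshold
$$
s_*:=\begin{cases}\alpha/2&\text{if }N>0,\\ \min\{1,-\alpha/(n-2)\}&\text{if }N=0,\ n\ge3,\\ 1&\text{if }N=0,\ n=2.\end{cases}
$$

We consider triples $(v,J,\nu)$, where $v$ is a $1$-form in $L^2(\Om)$, $J$ is a measure-valued $2$-form, and $\nu=\{\nu^s\}_{s\in(0,1)}$ is a non-decreasing, right-continuous family of finite positive measures on $\Om$. Such a triple is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(1)] $\nu^s\ge|J|$ for all $s$, and $\nu^s=0$ for $s<s_*$.
\item[(2)] $J$ is exact. If $N=0$ or $\kappa=\infty$, then $J=0$. If $0<N<\infty$, then $NJ$ is an integral boundary.
\item[(3)] If $\kappa<\infty$, then $dv=2\pi\kappa J$. If $E=0$, then $v=d\phi$ with $\phi\in H^1(\Om)$. If $0<E<\infty$, then $\sqrt E\,v=j(z)$ with $z\in H^1(\Om;\mathcal S^1)$.
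\item[(4)] If $n=2$ and $0<N<\infty$, then $\frac N2(\nu^s-|J|)$ is a finite sum of Dirac masses with non-negative integer weights, for all $s$.
\end{itemize}
Given $u_\e\in H^1(\Om;\R^2)$, we set
$$
v_\e:=\frac{j(u_\e)}{\sqrt{E_\e}},\qquad J_\e:=\frac{Ju_\e}{\pi N_\e},\qquad\nu_\e^s:=|J_\e\ast\rho_{\e^s}|\ud x .
$$
We write $u_\e\to(v,J,\nu)$ if $v_\e\rightharpoonup v$ weakly in $L^1$, $J_\e\to J$ in the flat norm, and $\nu_\e^s\weakstar\nu^s$ at every continuity point of $s\mapsto\nu^s(\Om)$. Finally, we set
$$
\mathcal F(v,\nu):=\frac12\int_\Om|v|^2\ud x+\pi\int_0^1\nu^s(\Om)\ud s .
$$

\begin{theorem}\label{main}
Let $n\ge2$ and let $E_\e$ be as above.
\begin{itemize}
\item[] \textup{(\textbf{Compactness})} If $GL_\e(u_\e)\le CE_\e$, then a subsequence of $u_\e$ converges to an admissible triple.
\item[] \textup{(\textbf{$\Gamma$-liminf inequality})} If $u_\e\to(v,J,\nu)$, then
$$
\liminf_{\e\to0}\frac{GL_\e(u_\e)}{E_\e}\ge\mathcal F(v,\nu).
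$$
\item[] \textup{(\textbf{$\Gamma$-limsup inequality})} For every admissible triple with $\mathcal F(v,\nu)<\infty$ there are maps $u_\e\to(v,J,\nu)$ such that
$$
\lim_{\e\to0}\frac{GL_\e(u_\e)}{E_\e}=\mathcal F(v,\nu).
$$
\end{itemize}
\end{theorem}

\begin{proof}
In Steps 1--3 we may assume that $GL_\e(u_\e)\le CE_\e$, and we only work with $G_\e$. We may therefore replace $u_\e$ by smooth maps, so close in $H^1$ that none of the limits is affected. Constants may now depend on the energy bound. Note that $\|J_\e\|_{L^1}\le C\lge$.

\step{Step 1: Proof of compactness.} The forms $\tilde v_\e:=v_\e/|u_\e|$, set equal to zero where $u_\e=0$, are bounded in $L^2$. Moreover $\|v_\e-\tilde v_\e\|_{L^1}\le C\e\sqrt{E_\e}\to0$. So, along a subsequence, $\tilde v_\e\rightharpoonup v$ in $L^2$ and $v_\e\rightharpoonup v$ in $L^1$.

Let $0\le s_1<s_2<1$. Theorem \ref{multi} with $R=\e^{s_1}$ and $K=\e^{s_2-1}$, after the substitution $r=\e^s$, gives
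\begin{equation}\label{key}
\pi\int_{s_1}^{s_2}\nu_\e^s(\Om_{\e^s})\ud s+\frac12\int_{Q_R}|\tilde v_\e|^2\ud x\le(1+o(1))\frac{G_\e(u_\e,\Om)}{E_\e}.
\end{equation}
For $s<\sigma$, the second estimate in \eqref{moll} gives
\begin{equation}\label{mono}
\nu_\e^s\le\nu_\e^\sigma\ast\rho_{\e^s}+\text{(a measure of mass at most }C\e^{\sigma-s}\lge).
\end{equation}
We evaluate \eqref{mono} on $\Om_{2\e^s}$ and average over $\sigma$ in the middle third of $(s,1)$. By \eqref{key},
\begin{equation}\label{bound}
\nu_\e^s(\Om_{2\e^s})\le\frac C{1-s}+o(1),\qquad\text{locally uniformly in }s\in(0,1).
\end{equation}
Extract a subsequence such that $\nu_\e^s\weakstar\tilde\nu^s$ for all rational $s$. By \eqref{mono} these limits are non-decreasing in $s$. Set $\nu^s:=\inf_{\sigma>s}\tilde\nu^\sigma$. By \eqref{mono} again, every limit point of $\nu_\e^s$ lies between $\sup_{\sigma<s}\tilde\nu^\sigma$ and $\nu^s$. Hence $\nu_\e^s\weakstar\nu^s$ at every continuity point.

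Let $r=\e^s$. A $1$-Lipschitz test form with compact support in $\Om$ is $O(r)$ outside $\Om_{2r}$, and it differs by $O(r)$ from its mollification. So $J_\e-\mathbf 1_{\Om_{2r}}(J_\e\ast\rho_r)$ has flat norm at most $Cr\lge$. By \eqref{bound} and the Arzel\`a-Ascoli theorem, a subsequence of $J_\e$ converges in the flat norm to a measure $J$. By lower semicontinuity, $|J|\le\nu^s$ for all $s$.

\step{Step 2: Admissibility of the limit.} The form $J$ is exact, as a limit of exact forms. The identity $dv_\e=2\pi(\sqrt{E_\e}/\lge)J_\e$ gives $dv=2\pi\kappa J$ if $\kappa<\infty$, and $J=0$ if $\kappa=\infty$. If $0<N<\infty$, then $NJ$ is an integral boundary by Theorem \ref{abo}.

If $0<E<\infty$, a subsequence of $u_\e$ converges weakly in $H^1$ to a map $z$ with values in $\mathcal S^1$, and $\sqrt E\,v=j(z)$. If $E=0$, let $c_\e$ be the mean value of $u_\e$. The numbers $c_\e$ are bounded, and $z_\e:=(u_\e-c_\e)/\sqrt{E_\e}$ is bounded in $H^1$. Since $v_\e-d\operatorname{Im}(\bar c_\e z_\e)\to0$ in $L^1$, the form $v$ is the differential of an $H^1$ function.

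By \eqref{moll}, $\nu_\e^s(\Om_{\e^s})\le C\e^{-s}\lge/\sqrt{E_\e}$. This tends to zero for $s<\alpha/2$, which proves (1) when $N>0$. Two cases remain.

\emph{The case $N=0$.} Fix an open set $V\subset\subset\Om$ and $\sigma\in(0,1)$. We claim that, for small $\e$, every $\f\in C_c^\infty(V)$ and every component $J_\e^{ab}$ of $J_\e$,
\begin{equation}\label{low}
|\langle J_\e^{ab},\f\rangle|\le C_\sigma\big(N_\e^{1/(n-2)}+\e^\sigma\lge\big)\Lip\f ,
\end{equation}
where the first term is absent if $n=2$. This implies $J=0$. Testing with mollifications at scale $\e^s$ of bounded functions, and taking $\sigma>s$, it also gives $\nu^s=0$ for $s<s_*$.

For $n=2$, \eqref{low} follows from Lemma \ref{few}, because $|\mu'|(V)<1$ forces $\mu'=0$. For $n\ge3$ we use the fact that the slices of a closed form have bounded variation (compare \cite{AK}). Take $(a,b)=(1,2)$ and $\Lip\f=1$, and write $x=(x',x'')\in\R^2\times\R^{n-2}$. For a smooth $2$-form $\xi$ that is closed near $\overline V$, set
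$$
\Phi[\xi](x''):=\int\f\,\xi^{12}\ud x' .
$$
For $k\ge3$ we have $\partial_k\xi^{12}=\partial_1\xi^{k2}+\partial_2\xi^{1k}$. Integrating by parts in $x'$ gives $\|\nabla\Phi[\xi]\|_{L^1}\le C\|\xi\|_{L^1(V)}$. Let $\Phi_0:=\Phi[J_\e]$ and $\Phi_1:=\Phi[J_\e\ast\rho_{\e^\sigma}]$. Then $\|\nabla\Phi_1\|_{L^1}\le C_\sigma$ by \eqref{bound}. Also $\|\Phi_0-\Phi_1\|_{L^1}\le C\e^\sigma\lge$: a translation of $J_\e$ in $x'$ can be moved onto $\f$, and a translation in $x''$ is controlled by $\Lip\f$ and by $\|\nabla\Phi_0\|_{L^1}\le C\lge$.

Apply Lemma \ref{few} to each slice of $V$, and let $Z$ be the set of those $x''$ for which the resulting bound on $|\mu'|$ is at least $1$. By Chebyshev's inequality, $|Z|\le C_\sigma N_\e$. Outside $Z$ we have $\mu'=0$, so $\int_{Z^c}|\Phi_0|\le C\e^\sigma\lge$. On $Z$, the Sobolev inequality in $\R^{n-2}$ gives $\int_Z|\Phi_1|\le C|Z|^{1/(n-2)}\|\nabla\Phi_1\|_{L^1}$. Since $\langle J_\e^{12},\f\rangle=\int\Phi_0$, this proves \eqref{low}.

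\emph{The case $n=2$, $0<N<\infty$.} Condition (4) is due to \cite{DP}; we give a short proof. Fix $V$ and $\sigma$ as above. Lemma \ref{few} provides measures $\mu'_\e=\sum_id_i\delta_{x_i^\e}$ with boundedly many atoms, such that $(Ju_\e-\pi\mu_\e')\ast\rho_{\e^s}\to0$ in $L^1_{\rm loc}(V)$ for $s<\sigma$. Along a subsequence the signs $d_i$ are fixed, the points converge, and $\log|x_i^\e-x_k^\e|/\log\e\to a_{ik}\in[0,\infty]$.

Let $s<\sigma$ be different from all the $a_{ik}$. The equivalence relation $a_{ik}>s$ splits the points into clusters of diameter $o(\e^s)$, at mutual distances much larger than $\e^s$. A cluster of total degree $d$ whose limit point lies in $V$ contributes $|d|$ to $N\nu^s$ and $d$ to $NJ$ at that point. Hence $N(\nu^s-|J|)$ has even non-negative weights in $V$. Since $V$ and $\sigma$ are arbitrary, (4) follows by right-continuity.

\step{Step 3: Proof of the $\Gamma$-liminf inequality.} If $\alpha=2$, then $\nu=0$, and the claim follows from $|\tilde v_\e|\le|\nabla u_\e|/\sqrt{E_\e}$. Otherwise let $\max\{0,\alpha/2\}<s_1<s_2<1$ in \eqref{key}. We have $|\Om\setminus Q_R|\le C(\e^2+\e^{2s_1})E_\e\to0$, so $\mathbf 1_{Q_R}\tilde v_\e\rightharpoonup v$ in $L^2$. By lower semicontinuity and Fatou's lemma,
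$$
\pi\int_{s_1}^{s_2}\nu^s(\Om)\ud s+\frac12\int_\Om|v|^2\ud x\le\liminf_{\e\to0}\frac{G_\e(u_\e,\Om)}{E_\e}.
$$
Let $s_2\to1$ and $s_1\to\max\{0,\alpha/2\}$, and recall that $\nu^s=0$ for $s<\alpha/2$.

\step{Step 4: Recovery sequences without dipoles.} Call a pair $(v,J)$ \emph{good} if there are maps with $|u_\e|\le1$ such that $v_\e\to v$ and $J_\e\to J$ in distributions, and
$$
\limsup_{\e\to0}\frac{GL_\e(u_\e)}{E_\e}\le\frac12\int_\Om|v|^2\ud x+\pi|J|(\Om).
$$
By Steps 1 and 3, every limit point of such a sequence has $\nu^s\equiv|J|$. Hence $u_\e\to(v,J,|J|)$. By a diagonal argument, a distributional limit of good pairs is good, provided the right-hand sides converge to that of the limit. We show that every pair satisfying (2) and (3) is good.

We first record a density fact. Since $\Om$ is Lipschitz, the flow of a smooth vector field transversal to $\partial\Om$ gives diffeomorphisms of $\R^n$ that map $\overline\Om$ into $\Om$ and tend to the identity in $C^1$. Let $\beta$ be a distributional $1$-form on $\Om$ such that $d\beta$ has finite mass. Pulling back, mollifying and cutting off, we obtain forms $\beta_h\in C_c^\infty(\R^n)$ with
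$$
\beta_h\to\beta\quad\text{in distributions},\qquad\int_\Om|d\beta_h|\ud x\to|d\beta|(\Om).
$$
If $\beta\in L^2$, then $\beta_h\to\beta$ in $L^2(\Om)$. If $\beta$ is closed, then $\beta_h$ is closed near $\overline\Om$.

If $0<\kappa<\infty$, we apply this to $\beta=v$ and use Proposition \ref{random} with $M_\e=\sqrt{E_\e}$. The limit energy is $\frac12\int|v|^2+\frac1{2\kappa}|dv|(\Om)$, as required. If $\kappa=\infty$, we argue in the same way with any smooth approximation of $v$ in $L^2$, since now $M_\e\lge=o(E_\e)$.

Let $\kappa=0$. We first check that $(0,J)$ is good. If $N=0$, take $u_\e=1$. If $0<N<\infty$, take the sequence given by Theorem \ref{abo}; then $v_\e\to0$ by Step 3. If $N=\infty$, write $2\pi J=d\beta$ and use Proposition \ref{random} with $M_\e=N_\e=o(\sqrt{E_\e})$.

Next, there are maps $z_\e\in H^1(\Om;\mathcal S^1)$ with $j(z_\e)/\sqrt{E_\e}\to v$ in $L^2$. If $E<\infty$, condition (3) lets us take $z_\e=e^{i\sqrt{E_\e}\phi}$ or $z_\e=z$. If $E=\infty$, we may assume that $v$ is smooth and closed near $\overline\Om$. Integral classes span the first cohomology of a smooth neighbourhood of $\overline\Om$. So $v=d\phi+\sum_lc_l\,j(\zeta_l)$ for finitely many smooth maps $\zeta_l$ with values in $\mathcal S^1$, and we take
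$$
z_\e:=e^{i\sqrt{E_\e}\phi}\prod_l\zeta_l^{\lfloor c_l\sqrt{E_\e}\rfloor}.
$$
Let $u_\e$ be the sequence for $(0,J)$. Then
$$
GL_\e(u_\e z_\e)\le GL_\e(u_\e)+\int_\Om j(u_\e)\cdot j(z_\e)\ud x+\frac12\int_\Om|j(z_\e)|^2\ud x .
$$
The middle term is $o(E_\e)$, since $v_\e\rightharpoonup0$ in $L^2$. By \eqref{product} and $dj(z_\e)=0$, the sequence $u_\e z_\e$ shows that $(v,J)$ is good.

\step{Step 5: Insertion of dipoles.} Suppose that $u_\e\to(v,J,\nu)$, with $|u_\e|\le1$ and $GL_\e(u_\e)\le CE_\e$. Let $\tau\in(s_*,1)$ and let $\gamma\ne0$ be a finite positive measure on $\Om$. If $n=2$ and $N<\infty$, assume that $\frac N2\gamma$ is a sum of Dirac masses with integer weights. We construct maps $u_\e'$ with $|u_\e'|\le1$ such that
\begin{equation}\label{insert}
u_\e'\to\big(v,J,\{\nu^s+\gamma\mathbf 1_{\{s\ge\tau\}}\}\big),\qquad
\frac{GL_\e(u_\e')}{E_\e}\le\frac{GL_\e(u_\e)}{E_\e}+\pi(1-\tau)\gamma(\Om)+o(1).
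\end{equation}

Set $\ell:=\e^\tau$. Since $\tau>s_*$, we have $N_\e\ell^2\le\e^c$ for some $c>0$ and all small $\e$. Moreover $N_\e\ell^{2-n}\to\infty$, unless $n=2$ and $N<\infty$. We can therefore choose finitely many points $x_l=x_l^\e$, at distance at least $6\ell$ from each other and at least $2/\lge$ from $\partial\Om$, such that
\begin{equation}\label{points}
\frac{m_0\ell^{n-2}}{N_\e}\sum_l\delta_{x_l}\weakstar\gamma,\qquad\text{with convergence of the total masses}.
\end{equation}
Indeed, a fixed cube $Q\subset\subset\Om$ has room for $\lfloor N_\e\ell^{2-n}\gamma(Q)/m_0\rfloor$ such points, because $N_\e\ell^2\to0$. It suffices to use a grid of cubes that is refined slowly. In the exceptional case $m_0=2$, and we place $\frac N2\gamma(\{x\})$ points near each atom $x$ of $\gamma$.

The set $\Sigma:=\bigcup_lB_{3\ell}(x_l)$ has measure at most $C\e^c$. The average of $G_\e(u_\e,\Sigma+y)$ over $|y|<1/\lge$ is thus at most $C\e^c\lge^nE_\e$. After translating all the points by one such $y$, we may assume that
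\begin{equation}\label{empty}
G_\e(u_\e,\Sigma)=o(N_\e).
\end{equation}
With $V_\eta$ as in Remark \ref{dipole}, let $z_\e:=V_{\e/\ell}((\cdot-x_l)/\ell)$ on each ball $B_\ell(x_l)$, and $z_\e:=1$ elsewhere. Set $u_\e':=u_\e z_\e$. By scaling and \eqref{points},
$$
\frac12\int_\Om|\nabla z_\e|^2\ud x\le\big(\pi(1-\tau)\gamma(\Om)+o(1)\big)E_\e,\qquad|\{|z_\e|<1\}|\le C\e^2N_\e,\qquad\|j(z_\e)\|_{L^1}\le C\ell N_\e .
$$
We have $|\nabla u_\e'|\le|\nabla u_\e|+|\nabla z_\e|$, and $\int|\nabla u_\e||\nabla z_\e|=o(E_\e)$ by \eqref{empty}. Also $W(|u_\e'|)\le W(|u_\e|)+C\mathbf 1_{\{|z_\e|<1\}}$. This proves the energy bound in \eqref{insert}.

By \eqref{product} and the bound on $\|j(z_\e)\|_{L^1}$, the limits $v$ and $J$ are unchanged. By \eqref{product} and \eqref{moll}, for every $s<1$,
$$
N_\e^{-1}(Ju_\e'-Ju_\e-Jz_\e)\ast\rho_{\e^s}\to0\qquad\text{in }L^1_{\rm loc}(\Om).
$$
If $s<\tau$, then $\|Jz_\e\ast\rho_{\e^s}\|_{L^1}\le C\e^{\tau-s}N_\e$, so the limit $\nu^s$ is unchanged. If $s>\tau$, then $Jz_\e\ast\rho_{\e^s}$ is supported in $\bigcup_lB_{2\ell}(x_l)$, and $|Jz_\e\ast\rho_{\e^s}|/(\pi N_\e)\weakstar\gamma$ by Remark \ref{dipole} and \eqref{points}. On the same set $Ju_\e\ast\rho_{\e^s}$ has mass $o(N_\e)$, by \eqref{empty}. Hence the two total variations add up in the limit, and \eqref{insert} is proved.

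\step{Step 6: Proof of the $\Gamma$-limsup inequality.} If $s_*=1$, then $\nu=0$ and Step 4 suffices. Otherwise choose $s_*<\tau_1<\dots<\tau_k<1$, and set
$$
\gamma_1:=\nu^{\tau_1}-|J|,\qquad\gamma_i:=\nu^{\tau_i}-\nu^{\tau_{i-1}}\quad\text{for }i\ge2 .
$$
Start from the sequence of Step 4 and apply Step 5 to each pair $(\tau_i,\gamma_i)$ with $\gamma_i\ne0$. In the planar logarithmic case this is allowed by (4). We obtain maps converging to $(v,J,\hat\nu)$, where $\hat\nu^s:=|J|+\sum_i\gamma_i\mathbf 1_{\{s\ge\tau_i\}}\le\nu^s$. The upper limit of their rescaled energies is at most $\mathcal F(v,\hat\nu)\le\mathcal F(v,\nu)$. As the partition of $(s_*,1)$ is refined, $\hat\nu^s\to\nu^s$ for almost every $s$.

By Step 1, for sequences with energy $O(E_\e)$ our convergence is equivalent to the convergence of $v_\e$, $J_\e$ and $\nu_\e^s\ud s$ against a countable family of test functions. A diagonal argument therefore gives $u_\e\to(v,J,\nu)$ with $\limsup GL_\e(u_\e)/E_\e\le\mathcal F(v,\nu)$. By Step 3 the limit exists and equals $\mathcal F(v,\nu)$.
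\end{proof}

\begin{remark}[The mass conjecture]
If $(v,J)$ satisfies (2) and (3), the choice $\nu^s\equiv|J|$ is admissible and minimizes $\mathcal F$. Hence, with respect to the convergence of $v_\e$ and $J_\e$ alone, $GL_\e/E_\e$ $\Gamma$-converges to
$$
\frac12\int_\Om|v|^2\ud x+\pi|J|(\Om),
$$
where $|J|$ is computed with the mass norm. For $n\ge4$ and $\lge\ll E_\e\ll\e^{-2}$, this is the statement conjectured in \cite[Remark 8]{BJOS}. That paper also allows non-radial continuous potentials $W(u)\ge c_0(1-|u|)^2$ vanishing on $\mathcal S^1$. These are covered in this range as well. Indeed, our lower bounds only involve $G_\e$, and for $N=\infty$ the maps of Step 4 can be taken with $|u_\e|\le1$ and $|\{|u_\e|<1\}|=o(\e^2E_\e)$.
\end{remark}

\begin{remark}[The planar logarithmic regime]
Let $n=2$ and $E_\e=\lge$. By (4) the family $\nu^s$ is piecewise constant, and minimizing over $v$ gives back \cite[Theorem 4.1]{DP}. There the potential is only required to stay away from zero at infinity. In this regime the Sobolev inequality, applied to $(|u_\e|-2)_+$, still gives $\int_\Om(1-|u_\e|)^2\ud x\le C\e^2\lge^2$. Thus $G_{\e'}(u_\e,\Om)\le GL_\e(u_\e)+C$ for $\e':=\e\lge$, and the proof goes through with the results of Section \ref{sec:pair} applied to $\e'$.
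\end{remark}

\end{document}
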